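\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\e}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\begin{document}

\title[Counting binary sequences with small sidelobes]{The number of binary sequences with\\small peak sidelobe level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_n$ be uniformly distributed on $\{-1,+1\}^n$ and let $M(A_n)$ be the largest magnitude of its aperiodic autocorrelations at nonzero shifts. Typically $M(A_n)$ is close to $\sqrt{2n\log n}$. We determine how likely it is to be smaller, by proving that
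\[
\log\Pr\big[M(A_n)\le K\sqrt n\big]\sim-\sqrt{8/\pi}\;n\,K^{-3}e^{-K^2/2}\quad\mbox{as $K\to\infty$},
\]
uniformly for $K\le(\sqrt2-\e)\sqrt{\log n}$. This is the value predicted by the heuristic, going back to Golay, that treats the autocorrelations as independent. The result includes large constant $K$, where the probability is exponentially small in $n$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{aperiodic autocorrelations} of a real sequence $y=(y_0,y_1,\dots,y_{n-1})$ are the numbers
\[
C_u(y)=\sum_{t=u}^{n-1}y_ty_{t-u}\quad\mbox{for $0\le u<n$},
\]
and its \emph{peak sidelobe level} is $M(y)=\max_{0<u<n}\abs{C_u(y)}$. We are interested in binary sequences, whose entries are $-1$ or $+1$. Radar and synchronisation call for binary sequences with small peak sidelobe level, and the survey~\cite{Schmidt2016} describes the resulting problems. Two of these have been resolved in recent preprints: there is no Barker sequence of length greater than $13$~\cite{OpenAI-Hadamard}, and the merit factor, which concerns the mean square of the sidelobes, is unbounded~\cite{OpenAI-Flat}.

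This paper addresses the question of \emph{how many} binary sequences of length $n$ have peak sidelobe level at most $K\sqrt n$. Let $A_n$ be uniformly distributed on $\{-1,+1\}^n$. After work of Moon and Moser~\cite{Moon1968}, Mercer~\cite{Mercer2006}, and Alon, Litsyn, and Shpunt~\cite{Alon2010}, it was proved by Schmidt~\cite{Schmidt2014} that $M(A_n)/\sqrt{n\log n}$ tends to $\sqrt2$ in probability. Mercer~\cite{Mercer2015} refined the upper bound. Thus the proportion in question drops from $1$ to $0$ near $K=\sqrt{2\log n}$. These results do not give its order of magnitude for smaller $K$, and do not show that it is positive there.

There is however a long-standing prediction. Golay~\cite{Golay1982} proposed to count sequences as if their autocorrelations were independent random variables (see also Bernasconi~\cite{Bernasconi1987}), and Ein-Dor, Kanter, and Kinzel~\cite{EinDor2002} applied such reasoning to the peak sidelobe level. Each $C_u(A_n)$ is a sum of $n-u$ independent signs. Hence, for $K\to\infty$ with $K\le\sqrt{2\log n}$, the expected number of sidelobes exceeding $K\sqrt n$ in magnitude is asymptotic to
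\[
\Lambda=\sqrt{8/\pi}\;n\,K^{-3}e^{-K^2/2},
\]
and independence would give the proportion $e^{-(1+o(1))\Lambda}$. Our main result confirms this prediction.

\begin{theorem}
\label{thm:main}
For each $\e\in(0,\frac12)$ there exists $K_0$ such that
\[
e^{-(1+\e)\Lambda}\le\Pr\big[M(A_n)\le K\sqrt n\big]\le e^{-(1-\e)\Lambda}
\]
for all $n$ and $K$ satisfying $K_0\le K\le(\sqrt2-\e)\sqrt{\log n}$.
\end{theorem}

At one end of the range we obtain, for each fixed $c\in(0,\sqrt2)$,
\[
\log\Pr\big[M(A_n)\le c\sqrt{n\log n}\big]\sim-\sqrt{8/\pi}\;\frac{n^{1-c^2/2}}{c^3(\log n)^{3/2}}\quad\mbox{as $n\to\infty$}.
\]
At the other end, $K$ is a large constant. There the theorem determines, to first order in $K$, the least redundancy $\Lambda/\log2$ of a binary code all of whose words have peak sidelobe level at most $K\sqrt n$. As a by-product, the minimum $\mu(n)$ of $M$ over binary sequences of length $n$ is $O(\sqrt n)$, whereas the bounds in~\cite{Schmidt2012} and~\cite{Mercer2015} have order $\sqrt{n\log n}$. We do not obtain the count for small constant $K$, nor do we determine the true order of $\mu(n)$ or decide whether $\mu(n)\to\infty$.

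The argument in~\cite{Schmidt2014} rests on the joint behaviour of two autocorrelations, while here we must handle up to a constant proportion of them at once. We view each $C_u$ as a random walk and steer it into the permitted interval at the least cost in entropy. One bias for each sequence entry steers all walks simultaneously, and convex duality shows that nothing cheaper is possible. This gives the upper bound in Theorem~\ref{thm:main}, and a lower bound for sequences in which a few sidelobes are still too large. To remove these exceptions, we show that the excess is a sequence with uniformly small Fourier transform. Such an excess can be cancelled by adding noise with a suitable spectrum, and we do this repeatedly while rounding to a binary sequence.

The description of entropy as a control cost is due to F\"ollmer~\cite{Follmer1985} and Bou\'e and Dupuis~\cite{Boue1998} (see also Lehec~\cite{Lehec2013}). The alternating truncation in Proposition~\ref{pro:split} is modelled on arguments of de Leeuw, Kahane, and Katznelson~\cite{deLeeuw1977} and of Lyubarskii and Vershynin~\cite{Lyubarskii2010}. Rounding in stages to avoid a logarithmic loss is familiar from Spencer's theorem~\cite{Spencer1985}, which concerns linear forms.

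\section{Preliminary Results}

This section has two independent parts, preceded by some standard estimates. Propositions~\ref{pro:walk} and~\ref{pro:moments} describe the steered walks and are used for both bounds in Theorem~\ref{thm:main}. Propositions~\ref{pro:split} and~\ref{pro:round} provide the rounding procedure needed for the lower bound.

\subsection{~}

Finite sequences are extended by zero. We write $\hat y(\alpha)=\sum_ty_te^{2\pi it\alpha}$, and $\abs y$, $\abs y_1$, $\abs y_\infty$ for the Euclidean, $\ell^1$, and maximum norms. The point of $[-\eta,\eta]$ nearest to $z$ is denoted by $[z]_\eta$. Put $N=4n$ and $\omega_u=1-\abs u/n$.

The letter $p$ denotes a fixed number with $p\ge2$, on which implied constants may depend, and $\norm F_p=(\E\abs F^p)^{1/p}$ for a random variable $F$. For a random sequence $y$, a random vector $X$ with at most $N$ entries, and a random matrix $P$ with at most $N$ rows $P_i$, define
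\begin{align*}
\norm{\hat y}_p^p&=\E\int_0^1\abs{\hat y}^p,&\norm X_p^p&=\frac1N\E\sum_i\abs{X_i}^p,\\
r_p(P)^p&=\frac1N\E\sum_i\abs{P_i}^p,&\norm P_p^p&=\frac1N\E\tr(PP^T)^{p/2}.
\end{align*}
Then $r_p(P)\le\norm P_p$ and $\norm{PQ}_p\le\norm P_{2p}\norm Q_{2p}$. Since $\abs{P_iQ}^2\le\abs{P_i}\,\abs{P_iQQ^T}$, the Cauchy--Schwarz inequality gives
\begin{equation}
r_p(PQ)^2\le r_p(P)\,\norm{PQQ^T}_p.\label{eqn:rows}
\end{equation}

Let $y$ have length $n$. A \emph{convolution matrix} of $y$ is a submatrix of one of the $n\times n$ matrices with entries $n^{-1/2}y_{i-j}$, $n^{-1/2}y_{j-i}$, or $n^{-1/2}y_{i+j}$. Up to a permutation of columns, such a matrix $T$ is part of a circulant of order $N$. The sampling inequality $\frac1N\sum_k\abs{\hat y(k/N)}^p=O(\int\abs{\hat y}^p)$ (see~\cite[Ch.~X]{Zygmund}) therefore gives
\begin{equation}
\norm T_p=O\big(n^{-1/2}\norm{\hat y}_p\big).\label{eqn:conv}
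\end{equation}

By a \emph{Gaussian function} we mean a locally Lipschitz function of a standard Gaussian vector of finite dimension. Its Jacobian matrix is denoted by $\nabla$. Besides the inequalities of Azuma, Burkholder, and Freedman~\cite{Freedman1975}, and Gaussian concentration for Lipschitz functions, we use the following moment bounds. Part~(ii) is~\cite[Thm.~2]{Boucheron2005} combined with Taylor's formula.

\begin{lemma}[Pisier~\cite{Pisier1986}; Boucheron, Bousquet, Lugosi, and Massart~\cite{Boucheron2005}]
\label{lem:poincare}
\leavevmode
\begin{enumerate}
\item[(i)] A real Gaussian function $F$ satisfies $\norm{F-\E F}_p=O(\norm{\,\abs{\nabla F}\,}_p)$. Hence a vector-valued Gaussian function $X$ satisfies $\norm{X-\E X}_p=O(r_p(\nabla X))$.
\item[(ii)] Let $F$ be a smooth function of independent random variables $x_s\in[-1,1]$, and let $\kappa_s$ be the maximum of $\abs{\partial_s^2F}$ as $x_s$ alone varies. Then $\norm{F-\E F}_p=O(\norm{\,\abs{\nabla F}+\abs\kappa\,}_p)$.
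\end{enumerate}
\end{lemma}

Let $H$ be the $N\times N$ matrix with entries $N^{-1/2}(\cos(2\pi jk/N)+\sin(2\pi jk/N))$. It is symmetric and orthogonal, and its entries have magnitude at most $\sqrt{2/N}$. The discrete Fourier transform of $y\in\R^N$ is bounded by $\sqrt N\,\abs{Hy}_\infty$. We regard elements of $\R^N$ as sequences of period $N$.

\begin{lemma}
\label{lem:window}
Let $\varphi:\Z\to[-A,A]$ be supported on an interval of length at most $N$, and suppose that the magnitudes of its second differences have sum at most $A/N$. If the discrete Fourier transform of $y\in\R^N$ is bounded by $L$, then $\widehat{\varphi y}$ is $O(AL)$ everywhere.
\end{lemma}
\begin{proof}
Summing by parts twice shows that $\hat\varphi(\alpha)=O(AN/(1+N^2\alpha^2))$ for $\abs\alpha\le\frac12$. By Fourier inversion, $\abs{\widehat{\varphi y}(\alpha)}\le\frac LN\sum_{k=0}^{N-1}\abs{\hat\varphi(\alpha-k/N)}=O(AL)$.
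\end{proof}

\subsection{~}
\label{sec:walks}

In this subsection and in Section~\ref{sec:main}, the number $\e$ is fixed, $K\le(\sqrt2-\e)\sqrt{\log n}$, and asymptotic statements refer to $K\to\infty$, uniformly in $n$. Put $\rho=e^{-K^2/2}$, so that
\[
\Lambda=\sqrt{8/\pi}\;\rho n/K^3\quad\mbox{and}\quad\rho n\ge n^\e.
\]
We write $f\lesssim g$ for $f\le K^{O(1)}g$, and call a quantity \emph{negligible} if it is $O(\rho^k)$ for every fixed $k$. Set
\[
\delta=K^{-2},\quad\beta=K^5,\quad m=\lceil K^{50}\rceil,\quad\ell=\lfloor n/(m+4)\rfloor,\quad\Delta=\ell/n,
\]
and let $B$ be a real number with $\abs{B-K}\le10\delta$. With $G$ a standard normal variable, define
\[
h(0,z)=\frac1{1+e^{\beta(z-B)}+e^{-\beta(z+B)}},\qquad h(s,z)=\E h(0,z+\sqrt s\,G),
\]
and put $\psi=-\log h$ and $w=1-h$. Primes denote derivatives with respect to $z$. The function $\psi(s,\cdot)$ is even, and it is convex because convolution preserves log-concavity. We have $w\le\psi$ and $\min(1,\psi)\le2w$.

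For $k\ge1$, direct differentiation gives $h^{(k)}=O(\beta^khw)$ at $s=0$, and hence $h^{(k)}=O(\beta^k\min(h,w))$ for all $s$. Since $\partial_sh=h''/2$ and $\min(1,w/h)\le2w$, it follows that
\begin{equation}
\partial_s^i\psi^{(k)}=O(\beta^{2i+k}w)\quad\mbox{for $(i,k)\ne(0,0)$}.\label{eqn:derivatives}
\end{equation}
It also follows that $h$ and $w$ change by a factor $O(e^{O(\beta\abs\zeta)})$ when $z$ changes by $\zeta$ and $s$ changes by at most $\Delta$.

Let $x_0,\dots,x_{n-1}$ be independent symmetric random variables with values in $[-1,1]$. We speak of the \emph{binary case} if they are signs. Put $t_j=(j+2)\ell$ and $s_j=(m-j)\Delta$ for $0\le j\le m$, and $J_j=[t_{j-1},t_j)$ for $1\le j\le m$. Note that $2\ell\le n-t_m\le3\ell$. Call a shift $u$ \emph{active} in $J_j$ if $u\le t_{j-1}$. Put
\[
Z_{u,j}=n^{-1/2}\sum_{t\in J_j}x_tx_{t-u}
\]
if $u$ is active in $J_j$, and $Z_{u,j}=0$ otherwise. For $0<u<n$, the \emph{steered walk} is defined by $S_{u,0}=0$ and
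\[
S_{u,j+1}=S_{u,j}-\Delta g_{u,j}+Z_{u,j+1},\quad\mbox{where $g_{u,j}=\psi'(s_j,S_{u,j})$}.
\]
Write $w_{u,j}=w(s_j,S_{u,j})$ and $W_j=\sum_uw_{u,j}$. In the binary case, let $\tilde g_{u,j}$ be the conditional expectation of $g_{u,m}$ given the $x_t$ with $t<t_j$.

Let $j(u)$ be the least $j$ with $u\le t_j$, or $m$ if there is none. Then $S_{u,j}=g_{u,j}=\tilde g_{u,j}=0$ for $j\le j(u)$. These three quantities are odd functions of $(Z_{u,1},\dots,Z_{u,m})$. They have mean zero, since multiplying each $x_t$ by $(-1)^{\lfloor t/u\rfloor}$ negates every $Z_{u,j}$.

\begin{proposition}
\label{pro:walk}
We have $\E w_{u,j}\le3\rho$ and $\Pr[\abs{S_{u,m}}>B+\delta]\le3e^{-K^3}$ for all $u$ and $j$, and
\begin{equation}
\sum_u\bigg(\E\psi(0,S_{u,m})+\frac\Delta2\sum_{j=0}^{m-1}\E g_{u,j}^2\bigg)\le(1+o(1))\Lambda.\label{eqn:cost}
\end{equation}
In the binary case, the left-hand side equals $(1+o(1))\Lambda$, and $\tilde g_{u,j}-g_{u,j}=O(\beta^4\Delta^{1/2}w_{u,j})$.
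\end{proposition}
\begin{proof}
We have $w(0,z)\le2e^{-K^3}$ for $\abs z\le B-\delta$ and $h(0,z)\le e^{-K^3}$ for $\abs z\ge B+\delta$. Thus, up to a negligible error, $w(s,0)$ lies between the two numbers $\Pr[\sqrt s\,\abs G>B\pm\delta]$. In particular $w(s,0)\le\rho$ for $s\le1$. Since $s_{j(u)}=\omega_u+O(\Delta)$ and $K\delta\to0$, we obtain
\begin{equation}
\sum_u\psi(s_{j(u)},0)\sim n\int_0^1\Pr\big[\sqrt s\,\abs G>K\big]\,ds\sim\Lambda.\label{eqn:Lambda}
\end{equation}

Let $j(u)\le j<m$ and condition on the $x_t$ with $t<t_j$. Then $Z=Z_{u,j+1}$ is a sum of $\ell$ martingale differences bounded by $n^{-1/2}$. Hence $\E Z=0$, $\E e^{\lambda Z}\le e^{\lambda^2\Delta/2}$, and $\E Z^2\le\Delta$, with $\E Z^2=\Delta$ in the binary case. Let $(f,f^*)$ be one of the pairs $(\psi,w)$, $(\psi',\beta w)$, $(e^\psi,e^\psi)$. Taylor's formula and~\eqref{eqn:derivatives} give
\[
\E f(s_{j+1},S_{u,j+1})=f-\Delta(\partial_sf+\psi'f')+\tfrac12f''\E Z^2+O(\beta^3\Delta^{3/2}f^*),
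\]
where the functions on the right are evaluated at $(s_j,S_{u,j})$. Since $\partial_s\psi=\frac12(\psi''-\psi'^2)$, the expression $\frac12f''-\partial_sf-\psi'f'$ equals $-\frac12\psi'^2$ for the first pair and vanishes for the other two. Note that $\psi$ and $e^\psi$ are convex and that $m\beta^3\Delta^{3/2}=O(K^{-10})$.

Using the first pair and $w\le\psi$, we find for $k\ge j\ge j(u)$ that the conditional expectation of $\psi(s_k,S_{u,k})$ is at most $2\psi(s_j,S_{u,j})$. Therefore
\begin{equation}
\E\big[w_{u,k}\mid x_t,\ t<t_j\big]\le4w_{u,j},\label{eqn:w}
\end{equation}
and also $\E w_{u,k}\le3\rho$ for all $k$. The same argument gives~\eqref{eqn:w} for a walk started at any point at time $j$. Summing the expansion over $j$ leaves an error $O(K^{-10}\rho)$ for each $u$, so~\eqref{eqn:Lambda} proves~\eqref{eqn:cost} and the equality in the binary case. The second pair and~\eqref{eqn:w} give the bound for $\tilde g_{u,j}-g_{u,j}$. The third pair gives $\E e^{\psi(0,S_{u,m})}\le3$, and the tail bound follows by Markov's inequality.
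\end{proof}

We next show that the steering terms for different shifts hardly interfere with each other. We write $g_j$ for the sequence $(g_{u,j})_u$, similarly $\tilde g_j$ and $w_j$, and $*$ for convolution.

\begin{proposition}
\label{pro:moments}
We have $\norm{W_j}_p=O(\rho n)$. Let $V$ be $g_j$ or, in the binary case, $\tilde g_j$. Then $\norm{\hat V}_p\lesssim\sqrt{\rho n}$ and, uniformly in $j$ and $t$,
\begin{equation}
\E(V*x)_t^2\le\E\abs V^2+o(\Lambda).\label{eqn:isometry}
\end{equation}
\end{proposition}
\begin{proof}
Since $0\le\Delta\psi''\le1$, induction shows that the first partial derivatives of $S_{u,j}$ with respect to $Z_{u,1},\dots,Z_{u,m}$ are bounded by $1$, and the second ones by $O(\beta^3)$. Let $V$ be $g_j$, $\tilde g_j$, or $w_j$. Then $V_u$ is a function of $Z_{u,1},\dots,Z_{u,m}$ which, together with its first and second partial derivatives, is $\lesssim w_{u,j}$ in magnitude. For $\tilde g_j$ this uses the Markov property of the walk and~\eqref{eqn:w}. Varying one or two of the $x_s$ changes $w_{u,j}$ only by a bounded factor.

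Put $\gamma^i_u=\partial V_u/\partial Z_{u,i}$ if $u$ is active in $J_i$, and $\gamma^i_u=0$ otherwise. Then
\begin{equation}
\abs{\gamma^i_u}\lesssim w_{u,j}\quad\mbox{and}\quad\abs{\gamma^i}^2\lesssim W_j.\label{eqn:gamma}
\end{equation}
Let $x^i$ be the restriction of $x$ to $J_i$. For $F=\hat V(\alpha)$ we have
\[
\partial_sF=n^{-1/2}\sum_i\sum_u\gamma^i_ue^{2\pi\sqrt{-1}\,u\alpha}\big(x_{s-u}1_{J_i}(s)+x^i_{s+u}\big),
\]
and $\abs{\partial_s^2F}\lesssim W_j/n$. Hence $\abs\kappa\lesssim\sqrt{W_j}$ in Lemma~\ref{lem:poincare}~(ii). By Parseval's identity,
\begin{equation}
\abs{\nabla F}^2\lesssim\frac1n\sum_i\int_0^1\abs{\hat\gamma^i(\alpha+\theta)}^2\big(\abs{\hat x(\theta)}^2+\abs{\hat x^i(-\theta)}^2\big)\,d\theta.\label{eqn:gradient}
\end{equation}

First take $V=w_j$ and $\alpha=0$, so that $F=W_j$. The maxima of $\abs{\hat x}$ and $\abs{\hat x^i}$ have $L^{2p}$ norm $O(\sqrt{n\log n})$. Thus
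\[
\norm{W_j}_p\le3\rho n+K^{O(1)}\sqrt{\log n}\,\norm{W_j}_p^{1/2},
\]
which proves the first claim because $\rho n\ge n^\e$.

Now let $V$ be $g_j$ or $\tilde g_j$, so that $\E F=0$. By Young's inequality, the $L^{p/2}(d\alpha)$ norm of the right-hand side of~\eqref{eqn:gradient} is
\[
\lesssim\frac{W_j}n\sum_i\bigg(\int_0^1\abs{\hat x}^p+\abs{\hat x^i}^p\bigg)^{2/p}.
\]
Since $\norm{\hat x}_{2p}$ and $\norm{\hat x^i}_{2p}$ are $O(\sqrt n)$, the second claim follows from the first.

Finally, let $u\ne v$, and put $s=t-u$ and $s'=t-v$. Averaging over the signs of $x_s$ and $x_{s'}$ bounds $\abs{\E[V_uV_vx_sx_{s'}]}$ by the expected maximum of $\abs{\partial_s\partial_{s'}(V_uV_v)}$ as these two variables vary. This maximum is $\lesssim w_{u,j}w_{v,j}/n$ unless $\abs{s-s'}\in\{u,v\}$, which means that $v=2u$ or $u=2v$. In those cases it is $\lesssim w_{u,j}/\sqrt n$. The terms with $u\ne v$ in the expansion of $\E(V*x)_t^2$ therefore have sum $\lesssim\E W_j^2/n+\E W_j/\sqrt n$, which is $O(\rho n(\rho+n^{-1/2}))$. This proves~\eqref{eqn:isometry}.
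\end{proof}

\subsection{~}

The following result says that, if a random vector rarely exceeds given bounds, then its excess can be taken to be uniformly small in the Fourier domain.

\begin{proposition}
\label{pro:split}
Put $p_0=800$. There is an absolute constant $c>0$ with the following property. Let $X$ be a Gaussian function with values in $\R^N$ such that $\E X=0$ and $\norm{\nabla X}_{p_0}\le A$, where $A\ge2$. Let $B_i\ge0$ and $\lambda_i\in(0,1]$ satisfy
\[
\frac1N\sum_i\lambda_i^{-p_0}\Pr\big[\abs{X_i}>B_i\big]\le q,\quad\mbox{where $0<q\le A^{-1/c}$}.
\]
Then, with probability at least $1-q^c$, we can write $X_i=X'_i+\lambda_iX''_i$ with $\abs{X'_i}\le B_i+q^c$ for all $i$ and $\abs{HX''}_\infty\le q^c$.
\end{proposition}
\begin{proof}
If $q\le N^{-2}$, then $X''=0$ works with probability at least $1-Nq\ge1-q^{1/2}$. Otherwise put $r=q^{1/6}$, so that $r\ge N^{-1/3}$, and put $r'=\max(r^2,N^{-1/3})$, $\tau=r^{1/8}$, and $p=100$. By taking $c$ small, we may assume that every quantity $O(A)$ below is at most $r^{-1/100}$.

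Let $f_i(z)=z-[z]_{B_i+\tau}$ and call $i$ \emph{exceptional} if $\abs{\E f_i(X_i)}>\tau$. Define $R_i=X_i$ if $i$ is exceptional, and $R_i=f_i(X_i)-\E f_i(X_i)$ otherwise. Then $\E R=0$ and $\abs{X_i-R_i}\le B_i+2\tau$. Moreover $\nabla R=D\nabla X$, where $D$ is the diagonal projection onto those $i$ that are exceptional or satisfy $\abs{X_i}>B_i+\tau$.

We have $\abs{\E f_i(X_i)}\le\norm{X_i}_2\Pr[\abs{X_i}>B_i]^{1/2}$, and $\norm X_2=O(A)$ by Lemma~\ref{lem:poincare}. The Cauchy--Schwarz inequality gives
\begin{equation}
\frac1N\sum_{i\text{ exceptional}}\lambda_i^{-p_0/2}=O(Ar^3/\tau)\le r^2/2.\label{eqn:exceptional}
\end{equation}
The number of $i$ with $\abs{X_i}>B_i+\tau$ is at most $Q=\sum_i[\max(\abs{X_i}-B_i,0)/\tau]_1$. We have $\E Q\le r^6N$, and $\abs{\nabla Q}$ is at most $\sqrt N/\tau$ times the operator norm of $\nabla X$. That operator norm has $L^p$ norm at most $N^{1/p}A$. By Lemma~\ref{lem:poincare},
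\[
\norm{N^{-1}\tr D}_p\le r^2/2+r^6+O(AN^{1/p-1/2}/\tau)\le r'.
\]

Let $L=\diag(\lambda_i)$ and $Y=HL^{-1}R$. Then $\nabla Y=HDP$, where $P=DL^{-1}\nabla X$. By~\eqref{eqn:exceptional} and the hypothesis, $\norm{DL^{-1}}_{4p}\le1$. Hence $\norm P_{2p}\le A$ and $\norm{\nabla Y}_{2p}\le A$. The rows of $HD$ have length at most $(2N^{-1}\tr D)^{1/2}$, so~\eqref{eqn:rows} and Lemma~\ref{lem:poincare} give $\norm Y_p=O(Ar'^{\,1/4})$. By Markov's inequality,
\[
\frac1N\sum_i\Pr\big[\abs{Y_i}>r'^{\,1/8}\big]\le r'^{\,6}.
\]

We may therefore repeat this step with $Y$, $r'$, $r'^{\,1/8}$, and $1$ in place of $X$, $r$, $B_i$, and $\lambda_i$. From now on $L$ is the identity, so only the bound $\norm{\nabla Y}_{2p}\le A$ is needed, and this bound persists. We stop as soon as $r'=N^{-1/3}$. At that point $\abs Y_\infty\le r'^{\,1/8}$ with probability at least $1-1/N\ge1-q^{1/2}$. The bounded parts split off in successive steps, and the last $Y$, contribute alternately to $X'$ and to $HX''$. Apart from $B_i$, their bounds have sum $O(q^{1/48})$, which is at most $q^c$ if $c$ is small.
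\end{proof}

\begin{definition}
A real sequence $\theta$ indexed by $\Z$ is \emph{$\zeta$-small} if it is even and finitely supported, $\theta_0=0$, and $\abs{\hat\theta}\le\zeta$ everywhere. A vector $(v_u)_{0<u<n}$ is \emph{$(B,\zeta)$-good} if there is a $\zeta$-small $\theta$ such that
\[
\abs{v_u-(n-u)\theta_u}\le B\sqrt n\quad\mbox{for $0<u<n$}.
\]
\end{definition}

We write $C(y)$ for the vector $(C_u(y))_{0<u<n}$.

\begin{corollary}
\label{cor:split}
Let $y$ be a Gaussian function with values in $[-1,1]^n$ and put $F=n^{-1/2}(C(y)-\E C(y))$. Suppose that $A\ge2$, that $\norm{\nabla F}_{p_0}\le A/2$, and that
\begin{equation}
\frac1n\sum_{0<u<n}\omega_u^{-p_0}\Pr\big[\abs{F_u}>B\big]\le q,\quad\mbox{where $0<q\le A^{-1/c}$}.\label{eqn:exceed}
\end{equation}
Then $C(y)-\E C(y)$ is $(B+q^c,O(q^c))$-good with probability at least $1-q^c$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{pro:split} with $B_i=B$, with $X_{\pm u}=F_u$ and $\lambda_{\pm u}=\omega_u$ for $0<u<n$, and with $X_i=0$ and $\lambda_i=1$ at the other residues modulo $N$. Let $\varphi$ be the trapezoid that equals $1$ on $[-n,n]$ and vanishes outside $(-2n,2n)$. Put $\theta_u=\varphi(u)(X''_u+X''_{-u})/(2\sqrt n)$ for $u\ne0$ and $\theta_0=0$. Lemma~\ref{lem:window} shows that $\theta$ is $O(q^c)$-small, since deleting one term of a sequence at most doubles the maximum of its Fourier transform.
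\end{proof}

\subsection{~}

The term $(n-u)\theta_u$ in the above definition is the expected autocorrelation of a stationary sequence, and we can cancel it as follows. Below, $c_1$ denotes a positive absolute constant that may change between occurrences.

\begin{lemma}
\label{lem:noise}
Let $\eta>0$ be sufficiently small and let $\theta$ be $\frac12\eta^4$-small. There is a Gaussian function $e=(e_0,\dots,e_{n-1})$ of independent standard normal variables $\nu_s$, with Lipschitz constant at most $2\eta^2$, such that $\E e=0$, $\abs e_\infty\le\eta$, and the following hold.
\begin{enumerate}
\item[(i)] There is an $\exp(-1/\eta)$-small $\theta'$ such that, for all $y\in[-1,1]^n$ and $0<u<n$,
\begin{gather*}
\E C_u(y+e)=C_u(y)+(n-u)(\theta'_u-\theta_u),\\
\Pr\big[\abs{C_u(y+e)-\E C_u(y+e)}>\tau\sqrt n\big]\le2\exp\big(-c_1\tau^2/(\eta^4\omega_u)\big).
\end{gather*}
\item[(ii)] The entry $e_t$ depends only on the $\nu_s$ with $s\le t$. Its conditional expectation given the $\nu_s$ with $s<t$ has mean square at most $\abs\theta^2/\eta^4$.
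\end{enumerate}
\end{lemma}
\begin{proof}
By the Fej\'er--Riesz theorem, $\eta^4-\hat\theta=\abs{\hat f}^2$ for a finite real sequence $f_0,f_1,\dots$ satisfying
\[
f_0^2=\exp\int_0^1\log(\eta^4-\hat\theta)\ge\eta^4\exp(-\abs\theta^2/\eta^8).
\]
Put $e_t=[(f*\nu)_t]_\eta$. The Lipschitz constant is at most $\max\abs{\hat f}\le2\eta^2$. Since $[\,\cdot\,]_\eta$ is odd and $1$-Lipschitz, the conditional expectation in~(ii) has magnitude at most $\abs{\sum_{k\ge1}f_k\nu_{t-k}}$. The mean square of this is $\eta^4-f_0^2\le\abs\theta^2/\eta^4$.

The sequence $f*\nu$ has variance $\eta^4$ and correlation $\varrho_u=-\theta_u/\eta^4$ at shift $u\ne0$. Expand $[\eta^2z]_\eta$ in orthonormal Hermite polynomials, with coefficients $a_k$ for $k\ge1$. Then $\E e_te_{t-u}=\sum_ka_k^2\varrho_u^k$, where $a_1=\eta^2\Pr[\abs G\le1/\eta]$ and $\sum_ka_k^2\le\eta^4$. With $\varrho_0=1$, the function $\hat\varrho$ is a probability density bounded by $3/2$, and so are its convolution powers. Thus $\theta'_u=\sum_ka_k^2\varrho_u^k-\eta^4\varrho_u$ for $u\ne0$ defines an $\exp(-1/\eta)$-small sequence, which proves the formula in~(i). The tail bound is Gaussian concentration, because $C_u(y+e)$ has Lipschitz constant $O(\eta^2\sqrt{n-u})$.
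\end{proof}

We now describe one stage of the rounding. The \emph{defect} of $y\in[-1,1]^n$ is $\frac1n\sum_t(1-\abs{y_t})$.

\begin{proposition}
\label{pro:round}
Let $\gamma>0$ be sufficiently small, let $n$ be sufficiently large, and let
\[
\max\big(n^{-8},\exp(-\gamma^{-1/5})\big)\le\eta\le\gamma.
\]
Let $y$ be a fixed sequence with $\abs y_\infty\le1-3\eta$ and defect at most $\gamma$, such that $\norm{\hat y}_{p_0}\le\sqrt n/\eta$ and $C(y)$ is $(B,\eta^5)$-good. Then there is a random sequence $y'$ with $\abs{y'}_\infty\le1-\eta$ such that, with probability $1-O(\gamma^{1/2})$:
\begin{enumerate}
\item[(i)] $y'$ has defect at most $\eta^{1/2}$, and $\abs{y'-y}_1\le\gamma^{1/2}n$;
\item[(ii)] $\int_0^1\abs{\hat y'}^{p_0}\le(\sqrt n/\eta^2)^{p_0}$;
\item[(iii)] $C(y')$ is $(B+2\gamma^{1/8}+2n^{-1/4},\eta^{10})$-good.
\end{enumerate}
Moreover, for each $z\in(-1,1)^n$, we can couple $y'$ with independent signs $a_t$ of mean $z_t$ so that $\E\abs{a-y'}_1\le\abs{z-y}_1+O(\eta n)$.
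\end{proposition}
\begin{proof}
Let $G_t$ be independent standard normal variables and define $\xi_t$ by
\[
y_t+\xi_t=(1-2\eta)\big[(G_t+\mu_t)/\eta\big]_1,
\]
where the number $\mu_t$ is chosen so that $\E\xi_t=0$. Then $\E\abs{\xi_t}$ and $\E\xi_t^2$ are at most $2(1-\abs{y_t})$. Let $\theta$ witness that $C(y)$ is good, let $e$ be given by Lemma~\ref{lem:noise} independently of $\xi$, and put $y'=y+\xi+e$.

We have $\E\abs{y'_t-\sgn(G_t+\mu_t)}=O(\eta)$. The last claim follows on taking $a_t=\sgn(G_t+\mu'_t)$ for suitable $\mu'_t$. Also $\norm{\hat\xi+\hat e}_{p_0}=O(\sqrt n)$. Now~(i) and~(ii) follow from Markov's inequality.

By Lemma~\ref{lem:noise}, the vector $\E C(y')$ is $(B,\exp(-1/\eta))$-good. Put $F=n^{-1/2}(C(y')-\E C(y'))$. The matrix $\nabla F$ is the product of a sum of two convolution matrices of $y'$ and the matrix $\nabla(\xi+e)$, whose operator norm is $O(1/\eta)$. Hence $\norm{\nabla F}_{p_0}=O(\eta^{-2})$ by~\eqref{eqn:conv}. Next,
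\[
C_u(y+\xi)-C_u(y)=\sum_t\xi_t(y_{t-u}+\xi_{t-u}+y_{t+u})
\]
is a martingale with at most $2(n-u)$ nonzero increments, each bounded by $4$. Its predictable quadratic variation is at most $8n\min(\gamma,\omega_u)\le8n\sqrt{\gamma\omega_u}$. With $\tau=\gamma^{1/8}+n^{-1/4}$, Freedman's inequality and Lemma~\ref{lem:noise}~(i) give
\[
\Pr\big[\abs{F_u}>\tau\big]\le4\exp(-c_1\gamma^{-1/4}\omega_u^{-1/2})+2\exp(-c_1n^{1/4}).
\]
By the lower bound for $\eta$, condition~\eqref{eqn:exceed} holds with $\tau$ in place of $B$, with $A=\eta^{-3}$, and with $q=\eta^{11/c}$. Corollary~\ref{cor:split} gives~(iii).
\end{proof}

\section{Proof of Main Theorem}
\label{sec:main}

We use the notation of Section~\ref{sec:walks}. Let $I(z)$ be the relative entropy of a sign of mean $z$ with respect to a uniform sign, so that
\[
\tfrac12z^2\le I(z)\le\tfrac12z^2(1+z^2).
\]
The relative entropy of a random binary sequence $a$ with respect to $A_n$ equals $\sum_t\E I(\E[a_t\mid a_0,\dots,a_{t-1}])$. We begin with the upper bound in Theorem~\ref{thm:main}.

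\begin{theorem}
\label{thm:upper}
We have $\Pr[M(A_n)\le K\sqrt n]\le e^{-(1-o(1))\Lambda}$.
\end{theorem}
\begin{proof}
Write the probability as $e^{-D}$. We may assume that $D\le\Lambda$. Let $a$ be uniformly distributed on the binary sequences with $M(a)\le K\sqrt n$, and put $b_t=\E[a_t\mid a_0,\dots,a_{t-1}]$. The relative entropy of $a$ is $D$, so $\frac12\E\abs b^2\le D$.

Realise $a$ as $a_t=\sgn(b_t-U_t)$, where the $U_t$ are independent and uniform on $[-1,1]$. Put $x_t=\sgn(-U_t)$ and $d=a-x$. The $x_t$ are independent uniform signs, and
\begin{equation}
\E\abs d_1=\E\abs b_1=O(n\sqrt\rho).\label{eqn:d}
\end{equation}
Form the steered walks from $x$, with $B=K+\delta$. Since $Y_u=C_u(a)/\sqrt n$ lies in $[-K,K]$, we have $\psi(0,Y_u)\le2e^{-K^3}$. Convexity of $\psi$ gives
\begin{equation}
\sum_u\E\psi(0,S_{u,m})+\sum_u\E\big[g_{u,m}(Y_u-S_{u,m})\big]\le o(\Lambda).\label{eqn:dual}
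\end{equation}
Only shifts that are active in $J_m$ contribute to the second sum. For such a shift, the terms of $C_u(a)$ with $t<t_{j(u)}$ contribute nothing, since $\tilde g_{u,j(u)}=0$. The rest of $Y_u-S_{u,m}$ is
\begin{equation}
n^{-1/2}\sum_{t\ge t_{j(u)}}\mu_{u,t}+n^{-1/2}\sum_{t\ge t_{j(u)}}b_ta_{t-u}+\Delta\sum_{j=0}^{m-1}g_{u,j},\label{eqn:three}
\end{equation}
where $\mu_{u,t}=(a_t-b_t)a_{t-u}-x_tx_{t-u}1_{t<t_m}$. We estimate the contributions of these three sums to~\eqref{eqn:dual}.

{\itshape The first sum.} Conditionally on all $U_s$ with $s\ne t$, the variable $\mu_{u,t}$ has mean zero. For $t<t_m$, the conditional mean of $x_t\mu_{u,t}$ is $d_{t-u}-\abs{b_t}a_{t-u}$. Write $g_{u,m}=g^0+x_tg^1$, where $g^0$ and $g^1$ do not depend on $x_t$. Then $\abs{g^1}\lesssim w_{u,m}/\sqrt n$, and $g^1=0$ for $t\ge t_m$. The total contribution has magnitude
\[
\lesssim n^{-1}\E\big[W_m(\abs b_1+\abs d_1)\big]=O(\rho^{5/4}n),
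\]
by the Cauchy--Schwarz inequality, Proposition~\ref{pro:moments},~\eqref{eqn:d}, and $\abs b_1+\abs d_1\le3n$. The contribution is therefore $o(\Lambda)$.

{\itshape The second sum.} Put $J_{m+1}=[t_m,n)$ and $\tilde g_{m+1}=g_m$. Conditioning at the end of each $J_j$ shows that the total contribution is
\[
n^{-1/2}\sum_{j=1}^{m+1}\sum_{t\in J_j}\E\big[b_t(\tilde g_j*a)_t\big]\ge-D-\frac1{2n}\sum_{j=1}^{m+1}\sum_{t\in J_j}\E(\tilde g_j*a)_t^2.
\]
We have $\int\abs{\hat a}^4=n^2+2\sum_{u>0}C_u(a)^2\le3K^2n^2$, so $\norm{\hat d}_4\lesssim\sqrt n$. By~\eqref{eqn:d}, $\norm{\hat d}_2^2=O(n\sqrt\rho)$. H\"older's inequality gives $\norm{\hat d}_3^2\lesssim\rho^{1/6}n$, and then by Proposition~\ref{pro:moments}
\[
\E\abs{\tilde g_j*d}^2\le\norm{\hat{\tilde g}_j}_6^2\,\norm{\hat d}_3^2\lesssim\rho^{7/6}n^2.
\]
We can thus replace $a$ by $x$ in the last double sum, with an error $o(\Lambda)$ in the result, and apply~\eqref{eqn:isometry}. Since $\Delta\E\abs{g_m}^2=O(\Delta\beta^2\rho n)=o(\Lambda)$, the contribution is at least
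\[
-D-\frac\Delta2\sum_{j=0}^{m-1}\E\abs{\tilde g_j}^2-o(\Lambda).
\]

{\itshape The third sum.} Its contribution is $\Delta\sum_u\sum_{j<m}\E[\tilde g_{u,j}g_{u,j}]$.

Substitute these estimates into~\eqref{eqn:dual} and use $\tilde gg-\frac12\tilde g^2=\frac12g^2-\frac12(\tilde g-g)^2$ to obtain
\[
D\ge\sum_u\bigg(\E\psi(0,S_{u,m})+\frac\Delta2\sum_{j=0}^{m-1}\E\big[g_{u,j}^2-(\tilde g_{u,j}-g_{u,j})^2\big]\bigg)-o(\Lambda).
\]
By Proposition~\ref{pro:walk}, the right-hand side is $(1+o(1))\Lambda-O(\beta^8\Delta\rho n)=(1+o(1))\Lambda$.
\end{proof}

For the lower bound, take $B=K-10\delta$ and $\eta=K^{-20}$, and form the steered walks from
\[
x_t=(1-3\eta)[G_t/\eta]_1,
\]
where the $G_t$ are independent standard normal variables. Then $v=\E x_t^2=1-O(\eta)$. Define the bias
\[
b_t=-\frac{(g_{j-1}*x)_t}{v\sqrt n}\quad\mbox{for $t\in J_j$ and $1\le j\le m$},
\]
and $b_t=0$ otherwise. The entry $b_t$ depends only on the $x_s$ with $s<t$. It changes sign when $x$ does, so $\E b=0$. By~\eqref{eqn:cost} and~\eqref{eqn:isometry},
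\begin{equation}
\tfrac12\E\abs b^2\le(1+o(1))\Lambda.\label{eqn:b_cost}
\end{equation}
Call a random matrix $P$ \emph{tame} if $\norm P_p\lesssim1$ for every fixed $p$. Products of two tame matrices, and sums of $K^{O(1)}$ uniformly tame matrices, are tame.

\begin{lemma}
\label{lem:bias}
The matrix $\nabla b$ is tame, $\norm{\hat b}_p\lesssim\sqrt{\rho n}$, and $\norm b_p\lesssim\rho^{1/4}$. Moreover
\begin{equation}
\abs{\E C(x+b)}^2\lesssim\rho^2n^2+n(\log n)^3,\label{eqn:mean}
\end{equation}
and the following quantity is negligible:
\begin{equation}
\frac1n\sum_u\Pr\big[\abs{C_u(x+b)-\E C_u(x+b)}>(B+3\delta)\sqrt n\big].\label{eqn:tail}
\end{equation}
\end{lemma}
\begin{proof}
By the theorem of M.~Riesz~\cite[Ch.~VII]{Zygmund}, restricting a sequence to an interval increases the $L^p$ norm of its Fourier transform by at most a factor depending on $p$. Hence
\[
\norm{\hat b}_p\lesssim n^{-1/2}\max_j\norm{\hat g_j}_{2p}\norm{\hat x}_{2p}\lesssim\sqrt{\rho n}
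\]
by Proposition~\ref{pro:moments}. By~\eqref{eqn:conv}, all convolution matrices of $x$, $g_j$, and $b$ are tame. Since $\nabla x$ is diagonal and bounded by $1/\eta$, the matrices $\nabla Z_i$ are tame, where $Z_i=(Z_{u,i})_u$. With $\gamma^i$ as in~\eqref{eqn:gamma}, we have $\nabla g_j=\sum_i\diag(\gamma^i)\nabla Z_i$.

The rows of $\nabla b$ indexed by $J_j$ form the matrix $-(T\nabla g_{j-1}+T'\nabla x)/v$, where $T$ and $T'$ are convolution matrices of $x$ and $g_{j-1}$. So $\nabla b$ is tame. The rows of $T\diag(\gamma^i)$ and of $T'$ have length $\lesssim\sqrt{W_{j-1}/n}$. Thus~\eqref{eqn:rows} gives $r_p(\nabla b)\lesssim\rho^{1/4}$, and Lemma~\ref{lem:poincare} gives the bound for $\norm b_p$.

For $r$ active in $J_j$, put
\[
\Gamma^j_{ur}=\frac1n\sum_{t\in J_j}(x_{t-u}x_{t-r}-v1_{u=r}),
\]
and put $\Gamma^j_{ur}=0$ for all other $r$. The matrix $\Gamma^j$ is tame, and $\norm{\Gamma^j_{ur}}_p=O(n^{-1/2})$ for each entry by Azuma's inequality. With $R=v^{-1}\sum_j\Gamma^jg_{j-1}$, the definition of $b$ gives
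\[
n^{-1/2}\sum_tb_tx_{t-u}=-\Delta\sum_{j=0}^{m-1}g_{u,j}-R_u.
\]
Therefore
\begin{equation}
\frac{C_u(x+b)}{\sqrt n}=S_{u,m}+U_u+\frac1{\sqrt n}\sum_tx_tb_{t-u}+\frac{C_u(b)}{\sqrt n}-R_u,\label{eqn:five}
\end{equation}
where $U_u$ collects the at most $5\ell$ terms $x_tx_{t-u}/\sqrt n$ that occur in no $Z_{u,j}$.

The first three terms in~\eqref{eqn:five} have mean zero, and $\abs{\E C(b)}^2\le\norm{\hat b}_4^4\lesssim\rho^2n^2$. Negating the $x_s$ with $s\equiv t\pmod r$ preserves $g_{r,j-1}$, and it negates $x_{t-u}x_{t-r}$ unless $r$ divides $u$. Hence $\abs{\E R_u}\lesssim n^{-1/2}d(u)$, where $d(u)$ is the number of divisors of $u$. Since $\sum_{u<n}d(u)^2=O(n(\log n)^3)$, we obtain~\eqref{eqn:mean}.

The probabilities that $\abs{S_{u,m}}>B+\delta$ and that $\abs{U_u}>\delta$ are negligible, by Proposition~\ref{pro:walk} and Azuma's inequality. By Markov's inequality with large $p$, it remains to show that each of the last three terms in~\eqref{eqn:five}, after subtracting its mean, defines a vector $X$ with $\norm X_p\lesssim\rho^{1/8}$.

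For the first of them this follows from Burkholder's inequality, since $\norm{\,\abs b\,}_p\le\norm{\hat b}_p$. The Jacobian of the second is $\nabla b$ multiplied on the left by a sum of two convolution matrices of $b$. These have rows of length at most $\abs b/\sqrt n$, so~\eqref{eqn:rows} and Lemma~\ref{lem:poincare} apply.

The Jacobian of $R$ has two parts. Differentiating $g_{j-1}$ gives the terms $\Gamma^j\diag(\gamma^i)\nabla Z_i$. Row $u$ of $\Gamma^j\diag(\gamma^i)$ has squared length
\[
\lesssim\sum_r(\Gamma^j_{ur})^2w_{r,j-1}\le W_{j-1}^{1/2}\Big(\sum_r(\Gamma^j_{ur})^4\Big)^{1/2},
\]
whose $L^p$ norm is $O(\rho^{1/2})$. By~\eqref{eqn:rows}, these terms have $r_p\lesssim\rho^{1/8}$. Differentiating $\Gamma^j$ with respect to $x_s$ gives in row $u$ the entry
\[
\frac1n\Big(1_{J_j}(s+u)(g_{j-1}*x)_{s+u}+\sum_rg_{r,j-1}1_{J_j}(s+r)x_{s+r-u}\Big).
\]
Up to translation, reflection, and restriction, both terms are convolutions of $g_{j-1}$ with a segment of $x$. By Parseval's identity and H\"older's inequality, the length of this row has $L^p$ norm $O(n^{-1/2}\norm{\hat g_{j-1}}_{2p})\lesssim\rho^{1/2}$. Lemma~\ref{lem:poincare} completes the proof.
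\end{proof}

We next modify $b$ slightly, so that both it and its Fourier transform become uniformly small.

\begin{lemma}
\label{lem:projection}
Let $\mathcal K$ be the convex set of sequences $y$ supported on $[\ell,n-\ell)$ such that $\abs y_\infty\le\eta$ and $\abs{\hat y}\le\rho^{1/5}\sqrt n$ everywhere. Let $b^*$ be the point of $\mathcal K$ nearest to $b$. Then $\nabla b^*$ is tame and $\E\abs{b-b^*}^2/n$ is negligible.
\end{lemma}
\begin{proof}
Projection onto a convex set is a contraction, so the singular values of $\nabla b^*$ are bounded by those of $\nabla b$. Regard $b$ as an element of $\R^N$. By Lemma~\ref{lem:bias} and the sampling inequality, $\norm b_p$ and $\norm{Hb}_p$ are $\lesssim\rho^{1/4}$. Thus Proposition~\ref{pro:split} applies to both $b$ and $Hb$, with $B_i=\rho^{2/9}$, $\lambda_i=1$, and $q=\rho^k$ for any fixed large $k$. With probability at least $1-2q^c$, we obtain $b=b^1+b^2=b^3+b^4$, where
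\[
\abs{b^1}_\infty,\ \abs{Hb^3}_\infty\le\rho^{2/9}+q^c\quad\mbox{and}\quad\abs{Hb^2}_\infty,\ \abs{b^4}_\infty\le q^c.
\]
Put $y=b^1-b^4=b^3-b^2$. Then $\abs y_\infty$ and $\abs{Hy}_\infty$ are at most $2\rho^{2/9}$, and $\abs{b-y}\le2q^c\sqrt N$. Let $\varphi$ be the trapezoid that equals $1$ on $[2\ell,n-2\ell]$ and vanishes outside $(\ell,n-\ell)$. Then $\varphi b=b$, and $\varphi y\in\mathcal K$ by Lemma~\ref{lem:window}. Hence $\abs{b-b^*}\le2q^c\sqrt N$. On the remaining event we use $\abs{b-b^*}\le\abs b$ and the Cauchy--Schwarz inequality.
\end{proof}

We can now prove the lower bound, which together with Theorem~\ref{thm:upper} establishes Theorem~\ref{thm:main}.

\begin{theorem}
\label{thm:lower}
We have $\Pr[M(A_n)\le K\sqrt n]\ge e^{-(1+o(1))\Lambda}$.
\end{theorem}
\begin{proof}
{\itshape Cancelling the mean.} Put $z=x+b^*$ and $f=b^*-b$. By Parseval's identity,
\[
\E\abs{C(z)-C(x+b)}^2\le\E\int_0^1\abs{\hat f}^2\big(2\abs{\hat x+\hat b}+\abs{\hat f}\big)^2.
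\]
By the Cauchy--Schwarz inequality and Lemmas~\ref{lem:bias} and~\ref{lem:projection}, this is $n^2$ times a negligible quantity. Hence~\eqref{eqn:mean} holds with $z$ in place of $x+b$, and~\eqref{eqn:tail} remains negligible with $z$ in place of $x+b$ and $4\delta$ in place of $3\delta$.

Define $\theta_u=\E C_{\abs u}(z)/(n-\abs u)$ for $0<\abs u<n$, and $\theta_u=0$ otherwise. For $u\ge n-\ell$ we have $C_u(z)=C_u(x)$, and so $\theta_u=0$. It follows that
\begin{equation}
n\abs\theta^2\lesssim\rho^2n+(\log n)^3.\label{eqn:theta}
\end{equation}
Since $\E\abs{\hat x}^2=vn$ and $b^*\in\mathcal K$, we have $\E\abs{\hat z}^2=vn+O(\rho^{1/5}n)$ everywhere. The sequence $(n-\abs u)\theta_u$ consists of the nonconstant Fourier coefficients of this function. Apply Lemma~\ref{lem:window} with $\varphi(u)=1/\omega_u$ for $\abs u\le n-\ell$, continued linearly to zero at $\abs u=n$. This gives $\abs{\hat\theta}\lesssim\rho^{1/5}$, so $\theta$ is $\frac12\eta^4$-small.

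Let $e$ be given by Lemma~\ref{lem:noise}, independently of $x$, and put $y=z+e$. Then $\abs y_\infty\le1-\eta$, and $\E C(y)$ is $(0,\exp(-1/\eta))$-good.

{\itshape Splitting off the excess.} Put $F=n^{-1/2}(C(y)-\E C(y))$. We have $\norm{\hat y}_p=O(\sqrt n)$ and $\nabla y$ is tame, so $\nabla F$ is tame. By the above and Lemma~\ref{lem:noise}~(i), the average over $u$ of $\Pr[\abs{F_u}>B+5\delta]$ is negligible. For $u<n-\ell$ we have $\omega_u^{-p_0}\lesssim1$. For $u\ge n-\ell$ we have $\omega_u\le\Delta$, and Azuma's inequality and Lemma~\ref{lem:noise}~(i) give $\Pr[\abs{F_u}>B]\le4\exp(-c_1K^2/\omega_u)$. Therefore the left-hand side of~\eqref{eqn:exceed}, with $B+5\delta$ in place of $B$, is negligible.

By Corollary~\ref{cor:split}, the vector $C(y)$ is $(B+6\delta,\rho^{40})$-good with probability $1-o(1)$. By Markov's inequality, with probability $1-o(1)$ the defect of $y$ is at most $K^{-16}$ and $\int\abs{\hat y}^{p_0}\le(\sqrt n/\rho^8)^{p_0}$.

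{\itshape Rounding.} On these events, apply Proposition~\ref{pro:round} to $y$ with the parameters $(\gamma_1,\eta_1)=(K^{-16},\rho^8)$. With probability $1-o(1)$, the resulting sequence $y'$ has properties~(i)--(iii).

Starting from any such $y'$, apply the proposition repeatedly with $(\gamma_{k+1},\eta_{k+1})=(\eta_k^{1/2},\eta_k^2)$, each time selecting an outcome with properties~(i)--(iii). The conclusions of one stage give the hypotheses of the next. Stop after the first stage $k\ge1$ with $\eta_k\le n^{-4}$, which happens after $O(\log\log n)$ stages, and replace each entry by its sign. This last replacement changes each autocorrelation by at most $2/n$, and the remaining term $(n-u)\theta_u$ has magnitude at most $1$.

The first stage increases the bound $B+6\delta$ by at most $3\delta$. All later operations together increase it by $O(\rho^{1/2}+n^{-1/4}\log\log n)$, which is less than $\delta$. Since $B+10\delta=K$ and $\sum_{k\ge2}\gamma_k^{1/2}=O(\rho^2)$, we have found a binary sequence $A$ with
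\begin{equation}
M(A)\le K\sqrt n\quad\mbox{and}\quad\abs{A-y'}_1=O(\rho^2n).\label{eqn:near}
\end{equation}

{\itshape Counting.} Put $y^\circ_t=x_t+[b_t]_\eta+e_t$. Given $x$ and $\nu$, let $a_0,\dots,a_{n-1}$ be independent signs with means $y^\circ_t$. Since $\abs{b^*_t}\le\eta$, we have $\abs{y^\circ_t-y_t}\le\abs{b_t-b^*_t}$. By Lemma~\ref{lem:projection} and the coupling in Proposition~\ref{pro:round}, we can arrange that $\abs{a-y'}_1\le\rho^2n$ with probability $1-o(1)$. Let $\mathcal E$ be the set of binary sequences within Hamming distance $c_2\rho^2n$ of a binary sequence of peak sidelobe level at most $K\sqrt n$. For a suitable absolute constant $c_2$, it follows from~\eqref{eqn:near} that $\Pr[a\in\mathcal E]=1-o(1)$.

The conditional mean of $a_t$, given all $x_s$, $\nu_s$, and $a_s$ with $s<t$, equals
\[
[b_t]_\eta+\E[e_t\mid\nu_s,\ s<t],
\]
which has magnitude at most $2\eta$. By Lemma~\ref{lem:noise}~(ii) and~\eqref{eqn:theta}, the mean squares of the second term have sum $o(\Lambda)$ over $t$. Convexity of $I$ and~\eqref{eqn:b_cost} now show that the relative entropy of $a$ with respect to $A_n$ is at most $(1+o(1))\Lambda$. This relative entropy is at least
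\[
-\Pr[a\in\mathcal E]\,\log\Pr[A_n\in\mathcal E]-\log2,
\]
and hence $\Pr[A_n\in\mathcal E]\ge e^{-(1+o(1))\Lambda}$. A Hamming ball of radius $c_2\rho^2n$ contains at most $\exp(O(K^2\rho^2n))=e^{o(\Lambda)}$ sequences. Dividing by this number completes the proof.
\end{proof}

\end{document}
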